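\documentclass[12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\K{{\mathbb K}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\A{{\mathcal A}}
\newcommand\B{{\mathcal B}}
\newcommand\V{{\mathcal V}}
\newcommand\LL{{\mathcal L}}
\newcommand\g{\mathfrak{g}}
\newcommand\kk{\mathfrak{k}}
\newcommand\sll{\mathfrak{sl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[A Stone--Weierstrass theorem]
{A Stone--Weierstrass theorem for the Lie algebras of vector fields}
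\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lie algebra of vector fields on a smooth manifold is dense in the Lie algebra of all vector fields if and only if it realizes every 3-jet at every point and distinct points have distinct isotropy subalgebras. It follows that compositions of the flows of two generic vector fields on a compact manifold approximate every diffeomorphism isotopic to the identity. An algebraic version of the criterion shows that a smooth Gizatullin surface has the algebraic density property unless its complete algebraic vector fields have a common zero.
\end{abstract}

\maketitle

\section{Introduction}

Leopoldo Nachbin proved that a unital algebra of smooth functions on a manifold is dense precisely when it separates points and tangent vectors \cite{Na}. For Lie algebras of vector fields no criterion of this kind seems to be known, although the question whether a given Lie algebra is dense is basic in two different theories.

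The first is geometric control theory. Lobry showed that the flows of two generic vector fields on a connected manifold can move any point to any other \cite{Lo}. Agrachev and Sarychev extended this to simultaneous control of finitely many points \cite{AS1} (see also \cite{ABS} and \cite{CLT}). Moving all points at once is possible for bracket generating families that are closed under multiplication by smooth functions \cite{AC}. For finite families, \cite{AS1} and \cite{AS2} give sufficient conditions, which require the generated Lie algebra to approximate other vector fields, and \cite{AS2} verifies them for special systems. To our knowledge it has remained open whether two generic fields suffice to approximate all diffeomorphisms isotopic to the identity.

The second theory began with the work of Anders\'en and Lempert \cite{AL} and is surveyed in \cite{FK}. Following Varolin \cite{Va}, a smooth complex affine variety is said to have the algebraic density property if its complete algebraic vector fields generate the Lie algebra of all algebraic vector fields. The main tool for verifying it is the sufficient criterion of Kaliman and Kutzschebauch \cite{KK1}, which calls for compatible pairs of vector fields. For $SL_2$-varieties such pairs were studied in \cite{ADFHK}. The question of which smooth Gizatullin surfaces have this property has been treated one family at a time: Danielewski surfaces in \cite{KK2}, Danilov--Gizatullin surfaces in \cite{Do}, and surfaces completed by four rational curves in \cite{AKP}. The holomorphic density property was proved in \cite{An} for surfaces with a reduced degenerate fibre.

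In this paper we give necessary and sufficient conditions for a Lie algebra of vector fields to be dense on a smooth manifold, and to contain all vector fields on a smooth affine variety. We use them to answer both questions. Two generic vector fields generate a dense Lie subalgebra, and on a compact manifold their flows generate a dense subgroup of the identity component of the diffeomorphism group. A smooth Gizatullin surface has the algebraic density property if and only if its complete algebraic vector fields have no common zero.

Our method comes from the work of Billig, Nilsson and Zaidan on gauge modules \cite{BNZ}. They prove irreducibility by extracting multiplication by functions from the action of vector fields and then applying the Nullstellensatz, and they show that the only obstruction is the de Rham complex. (Multiplication operators play a similar role for tensor products in \cite{FKK}.) We apply this idea to a subalgebra $\g$, viewed as a module over itself. The operators of \cite{BNZ} are built from particular vector fields, which need not belong to $\g$. We replace them with a universal polynomial of the type constructed by Razmyslov \cite{R1}, \cite{R2} in order to recover the functions on a variety from its vector fields. This makes $\g$ a module over an algebra of functions, and simple conditions on $\g$ force that algebra to be large.

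We also obtain the algebraic density property for all smooth flexible varieties with a faithful action of a reductive group of dimension at least two. We do not decide whether flexibility alone is sufficient in dimension three or more.

The paper is organized in the following way. Section 2 fixes the notation and states the conditions that enter our criteria. In Section 3 we construct functions that preserve a given Lie algebra of vector fields. Section 4 treats smooth manifolds and generic pairs of vector fields, and Section 5 treats affine varieties. In Section 6 we turn to the density property and Gizatullin surfaces.

\section{Definitions and Notations}

We work in two settings. In the \emph{smooth setting}, $\K=\R$ and $X$ is a second countable $C^\infty$ manifold without boundary. We write $\A$ and $\V$ for the smooth functions and the smooth vector fields on $X$, with the topology of uniform convergence of all derivatives on compact sets. In the \emph{algebraic setting}, $\K$ is an algebraically closed field of characteristic $0$, $X$ is a smooth irreducible affine variety, $\A$ is its algebra of regular functions, and $\V=\Der\A$. In both cases $N=\dim X\geq1$, and
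\begin{equation}\label{leibniz}
[\xi,f\eta]=\xi(f)\eta+f[\xi,\eta]\qquad\text{for } f\in\A,\ \xi,\eta\in\V .
\end{equation}

By coordinates at $p\in X$ we mean functions $t_1,\ldots,t_N$ that vanish at $p$ and have linearly independent differentials there. We write $\partial_i=\partial/\partial t_i$. The Lie algebra $\LL=\Der\K[t_1,\ldots,t_N]$ is graded,
\[\LL=\LL_{-1}\oplus\LL_0\oplus\LL_1\oplus\ldots,\]
where $\LL_d$ has a basis of monomial fields $t^a\partial_i$ with $|a|=d+1$. Taylor expansion identifies the space $J^r_p$ of $r$-jets of vector fields at $p$ with $\LL_{-1}\oplus\ldots\oplus\LL_{r-1}$.

Throughout, $\g$ is a Lie subalgebra of $\V$ over $\K$, and $\g_p=\{\xi\in\g\mid\xi(p)=0\}$ is its isotropy subalgebra at $p$.

\begin{definition}
We call $\g$ full at $p$ if the map $\g\to J^3_p$ is surjective. We say that $\g$ separates points if $\g_p\neq\g_q$ whenever $p\neq q$.
\end{definition}

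\begin{definition}
A function $f\in\A$ is a multiplier of $\g$ if $f\g\subset\g$. The set of multipliers is denoted by $\A(\g)$.
\end{definition}

Clearly $\A(\g)$ is a unital subalgebra of $\A$. By (\ref{leibniz}), it is stable under the action of $\g$.

\medskip

\textbf{Example.} The Lie algebra $\sll_2(\R)$ acting on the projective line separates points and realizes all 2-jets, but it is not full at any point. The $\pi$-periodic vector fields on $\R/2\pi\mathbb Z$ form a Lie algebra that is full everywhere and does not separate points. Neither algebra is dense. In the algebraic setting a third obstruction appears. On the variety $X=\{t_1\neq0\}\subset\mathbb A^N$, the Lie algebra $\LL$ is full everywhere and separates points, but $t_1^{-1}\partial_1\notin\LL$.

\section{Multipliers}

For a multilinear associative polynomial $F(x_1,\ldots,x_k)$ and elements $\xi_1,\ldots,\xi_k$ of a Lie algebra, we abbreviate the operator $F(\ad\xi_1,\ldots,\ad\xi_k)$ to $F(\xi_1,\ldots,\xi_k)$. Put
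\[m=N^2+2N=\dim\sll_{N+1}.\]

\begin{definition}
A nonconstant multilinear associative polynomial with rational coefficients is called balanced if its variables can be partitioned into sets of size $m$, in each of which it is alternating.
\end{definition}

The next three statements are in essence due to Razmyslov \cite{R1}, \cite{R2}. We include proofs because we need to know how the resulting functions depend on jets.

\begin{lemma}\label{order}
Let $F$ be balanced. There is a multilinear map $\Phi_F$ from $k$-tuples of 2-jets to $N\times N$ matrices, defined over $\Q$, such that in any coordinates at any point $p$
\[\bigl(F(\xi_1,\ldots,\xi_k)\eta\bigr)(p)=\Phi_F(j^2_p\xi_1,\ldots,j^2_p\xi_k)\,\eta(p).\]
If $\Phi_F$ is nonzero on a tuple of monomial fields, then one of these fields lies in $\LL_1$.
\end{lemma}

\begin{proof}
The left hand side depends only on finite jets at $p$. By multilinearity we may therefore assume that $\xi_i\in\LL_{d_i}$ and $\eta\in\LL_d$ are monomial fields. Suppose that the left hand side is not zero. Then $d+\sum d_i=-1$, and the $m$ fields in each alternating set are distinct.

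Suppose that such a set has $a\leq N$ elements in $\LL_{-1}$ and $b\leq N^2$ elements in $\LL_0$. The sum of the degrees of its elements is at least
\[-a+(m-a-b)=2(N-a)+(N^2-b)\geq0 .\]
It is zero only if $a=N$, $b=N^2$ and the other $N$ elements lie in $\LL_1$. Since $d\geq-1$, the sum must be zero for every set, and $d=-1$. Thus only the value of $\eta$ and the 2-jets of the $\xi_i$ contribute, and each set contains elements of $\LL_1$.
\end{proof}

\begin{lemma}\label{nonzero}
There is a balanced polynomial $F$ with $\Phi_F\neq0$.
\end{lemma}

\begin{proof}
The fields $\partial_i$, $t_i\partial_j$ and $t_i\sum_jt_j\partial_j$ span a subalgebra of $\LL$ isomorphic to $\sll_{N+1}$. By Lemma \ref{order} it is enough to find a balanced polynomial that does not vanish on the adjoint representation of $\sll_{N+1}$. By multilinearity we may test this on the compact form $\kk=\mathfrak{su}(N+1)$. Let $\kappa$ be the Killing form of $\kk$, and let $e_1,\ldots,e_m$ be an orthonormal basis for $-\kappa$.

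First we allow some variables outside the alternating sets. The operators $\ad e_i$ are linearly independent, and by Burnside's theorem they generate the algebra $R=\End\kk$. Choose linear maps $\lambda_i\colon R\to R$ with $\lambda_i(\ad e_j)=\delta_{ij}\cdot1$. Then
\[\sum_{\sigma\in S_m}\sgn(\sigma)\,\lambda_1(\ad e_{\sigma(1)})\cdots\lambda_m(\ad e_{\sigma(m)})=1 .\]
As $R$ is a matrix algebra, each $\lambda_i$ is a linear combination of maps $x\mapsto uxv$, where $u$ and $v$ are words in the $\ad e_j$. Expand the sum accordingly, pick a nonzero term, and replace the letters of the words by distinct variables. We obtain a multilinear polynomial $P(x_1,\ldots,x_m;y_1,\ldots,y_s)$, alternating in the $x_i$, such that
\[P_a=P(e_1,\ldots,e_m;e_{a_1},\ldots,e_{a_s})\neq0\]
for some multi-index $a$. Let $\widetilde P$ be obtained from $P$ by reversing all words, and put
\[Q=P(x;y)\,\widetilde P(x';y'),\]
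where $x'$ and $y'$ are new variables. The operators $\ad e_j$ are skew-adjoint. So if we substitute $x_i=x_i'=e_i$ and $y_j=y'_j=e_{a_j}$ in $Q$ and sum over all $a$, we get
\begin{equation}\label{positive}
\pm\sum_aP_aP_a^*\neq0 .
\end{equation}

Next we absorb the variables $y_j,y_j'$ into new alternating sets. Let $H$ be a multilinear polynomial that is alternating in $x_1,\ldots,x_m$. For new variables $z,w$ put
\[H^{z,w}=\sum_{i=1}^mH(x_1,\ldots,[z,[w,x_i]],\ldots,x_m,\ldots).\]
This polynomial keeps the alternating sets of $H$. Since $\dim\kk=m$, its value on $\kk$ equals the value of $H$ multiplied by $\operatorname{tr}(\ad z\ad w)=\kappa(z,w)$.

Suppose that $y,y'$ are variables of $H$ lying outside its alternating sets. Rename them $z_1,w_1$, and apply the above operation with the pairs $(z_2,w_2),\ldots,(z_m,w_m)$. Then alternate over $z_1,\ldots,z_m$ and over $w_1,\ldots,w_m$. The resulting polynomial has two more alternating sets, and at $z_i=w_i=e_i$ its value is
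\[\sum_{\sigma,\tau\in S_m}\sgn(\sigma\tau)\prod_{i=2}^m\kappa(e_{\sigma(i)},e_{\tau(i)})\;H|_{y=e_{\sigma(1)},\,y'=e_{\tau(1)}}
=\pm(m-1)!\sum_{j=1}^mH|_{y=y'=e_j},\]
because only the terms with $\sigma=\tau$ survive. Starting from $Q$, do this for each of the pairs $(y_j,y_j')$. We arrive at a balanced polynomial, one of whose values is a nonzero multiple of (\ref{positive}).
\end{proof}

\begin{proposition}\label{scalar}
There is a balanced polynomial $F$ for which $\Phi_F$ is nonzero and takes scalar values. Consequently, there is a multilinear map $\varphi\colon\V^k\to\A$ such that
\[F(\xi_1,\ldots,\xi_k)\,\eta=\varphi(\xi_1,\ldots,\xi_k)\,\eta\qquad\text{for all }\xi_1,\ldots,\xi_k,\eta\in\V .\]
In any chart, $\varphi$ is a nonzero expression with constant coefficients in the components of the $\xi_i$ and their first and second derivatives.
\end{proposition}

\begin{proof}
Let $E\subset M_N(\Q)$ be the span of the values of all the maps $\Phi_F$ on rational jets. If $F$ and $G$ are balanced polynomials in disjoint variables, then $FG$ is balanced and $\Phi_{FG}=\Phi_F\Phi_G$. So $E$ is closed under multiplication. Linear changes of coordinates show that it is stable under conjugation by $GL_N(\Q)$, and $E\neq0$ by Lemma \ref{nonzero}. Hence $E=\Q\cdot1$ or $E=M_N(\Q)$.

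In the first case we are done. In the second, take a multilinear central polynomial $c(y_1,\ldots,y_l)$ for $M_N(\Q)$, that is, one whose values are scalar and not all zero \cite{Fo}, \cite{R2}. By multilinearity there are balanced $F_1,\ldots,F_l$ in disjoint variables with $c(\Phi_{F_1},\ldots,\Phi_{F_l})\neq0$. Then $F=c(F_1,\ldots,F_l)$ has the required property.

By Lemma \ref{order}, in each chart the operator $F(\xi_1,\ldots,\xi_k)$ is multiplication by a function. These functions agree on overlaps, since the operator does not depend on the chart.
\end{proof}

\textbf{Example.} For $N=1$ we may take $F=\sum_{\sigma\in S_3}\sgn(\sigma)x_{\sigma(1)}x_{\sigma(2)}x_{\sigma(3)}$. Let $f\partial$ act on densities of weight $\lambda$ by $f\partial+\lambda f'$. Evaluated on three such operators, $F$ is multiplication by $(\lambda-\lambda^2)W$, where $W$ is the Wronskian of their coefficients. Up to sign, this factor is the operator $E_{11}^2-E_{11}$ that appears in \cite{BNZ}. It vanishes on the de Rham modules $\lambda=0,1$, while the adjoint module has $\lambda=-1$ and $\varphi=-2W$.

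\medskip

We fix $F$ and $\varphi$ as in Proposition \ref{scalar}, and denote by $\B(\g)$ the span of the functions $\varphi(\xi_1,\ldots,\xi_k)$ with $\xi_i\in\g$. The operators $\ad\xi_i$ preserve $\g$, so
\[\B(\g)\subset\A(\g).\]
Taking the commutator of $\ad\xi$ with $F(\xi_1,\ldots,\xi_k)$ gives
\[\xi\bigl(\varphi(\xi_1,\ldots,\xi_k)\bigr)=\sum_i\varphi(\xi_1,\ldots,[\xi,\xi_i],\ldots,\xi_k).\]
Thus $\B(\g)$ is stable under $\g$.

\begin{proposition}\label{separate}
(a) If $\g$ is full at $p$, then the differentials of the functions in $\B(\g)$ span $T_p^*X$.

(b) If $\g$ is full at $p$ and $q$, and $\g_p\neq\g_q$, then $f(p)\neq f(q)$ for some $f\in\B(\g)$.
\end{proposition}

\begin{proof}
(a) Choose coordinates at $p$ and monomial fields $\zeta_1,\ldots,\zeta_k$ on which $\Phi_F$ is nonzero. By Lemma \ref{order} we may assume, after renumbering, that $\zeta_1\in\LL_1$. Let $v\in T_pX$ be nonzero, and let $\partial_v$ be the corresponding constant field. The map $\ad\partial_v\colon\LL_2\to\LL_1$ is surjective, so $\zeta_1=[\partial_v,\theta]$ for some $\theta\in\LL_2$.

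Choose $\xi_1\in\g$ with 3-jet $\theta$, and $\xi_i\in\g$ with 2-jet $\zeta_i$ for $i\geq2$. Since $\varphi$ has constant coefficients, the derivative of $\varphi(\xi_1,\ldots,\xi_k)$ along $v$ is
\[\sum_i\varphi(\xi_1,\ldots,[\partial_v,\xi_i],\ldots,\xi_k)(p).\]
The terms with $i\geq2$ vanish because $j^2_p\xi_1=0$. The first term is the nonzero scalar $\Phi_F(\zeta_1,\ldots,\zeta_k)$.

(b) Both isotropy subalgebras have codimension $N$ in $\g$. So there is $\xi\in\g$ with $\xi(q)=0$ and $\xi(p)\neq0$. By (a), there is $u\in\B(\g)$ with $\xi(u)(p)\neq0$. The function $f=\xi(u)$ lies in $\B(\g)$ and vanishes at $q$.
\end{proof}

\section{Smooth Manifolds}

In this section we are in the smooth setting. Nachbin's theorem \cite{Na} states that a unital subalgebra of $\A$ is dense if it separates the points of $X$ and its differentials span every cotangent space. Here is our main result.

\begin{theorem}\label{main}
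A Lie subalgebra $\g\subset\V$ is dense if and only if it is full at every point and separates points.
\end{theorem}

\begin{proof}
A dense subspace of $\V$ maps onto the finite-dimensional spaces $J^3_p$ and $T_pX\oplus T_qX$, so the conditions are necessary.

Suppose that they hold. By Proposition \ref{separate} and Nachbin's theorem, $\A(\g)$ is dense in $\A$. Hence the closure of $\g$ contains $f\xi$ for all $f\in\A$ and $\xi\in\g$. Since $\g$ spans every tangent space, a partition of unity shows that each vector field with compact support is a finite sum of such products. These vector fields are dense in $\V$.
\end{proof}

\begin{theorem}\label{generic}
The pairs $(\xi,\eta)$ that generate a dense Lie subalgebra of $\V$ form a residual subset of $\V\times\V$. If $X$ is compact, this subset is open and dense.
\end{theorem}

\begin{proof}
Let $D=2\dim J^3_p$ and $L=D+2N$. Call a pair $(\zeta,\eta)$ \emph{good at $(p,q)$} if the jets of the fields
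\[\eta_j=(\ad\zeta)^{4j}\eta,\qquad 0\leq j<L,\]
span $J^3_p\oplus J^3_q$. Call it \emph{good} if this holds for all distinct $p,q$ with $\zeta(p)\neq0$ and $\zeta(q)\neq0$. We claim that good pairs form a residual set.

Fix a Riemannian metric, a number $\varepsilon>0$, and a compact set $K\subset X\times X$ disjoint from the diagonal. For $\zeta\in\V$ let $K_\zeta$ be the compact set of $(p,q)\in K$ with $|\zeta(p)|\geq\varepsilon$ and $|\zeta(q)|\geq\varepsilon$. Let $O$ be the set of pairs $(\zeta,\eta)$ that are good at all points of $K_\zeta$. The complement of $O$ is the projection of a closed subset of $\V\times\V\times K$, so $O$ is open. The set of good pairs is a countable intersection of sets of this form, so it is enough to show that $O$ is dense.

Fix $(\zeta,\eta)$. For $(p,q)\in K_\zeta$, choose coordinates at $p$ and at $q$ in which $\zeta=\partial_1$. For any $\theta\in\V$, the 3-jets of the fields $(\ad\zeta)^{4j}\theta$ with different $j$ involve disjoint sets of Taylor coefficients of $\theta$. Hence the linear map
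\[\V\to(J^3_p\oplus J^3_q)^L,\qquad\theta\mapsto\bigl(j^3_p(\ad\zeta)^{4j}\theta,\ j^3_q(\ad\zeta)^{4j}\theta\bigr)_{0\leq j<L},\]
is surjective. By compactness, there is a finite-dimensional subspace $E\subset\V$ on which it is surjective for all $(p,q)$ in an open neighbourhood $U$ of $K_\zeta$. Applying this map to $\eta+\theta$ with $\theta\in E$, we get a submersion from $E\times U$ to the total space of the vector bundle over $U$ with fibres $(J^3_p\oplus J^3_q)^L$.

The $L$-tuples that fail to span form a finite union of submanifolds, each of codimension at least $L-D+1=2N+1$. Their preimages in $E\times U$ have dimension less than $\dim E$, so they project to a set of measure zero in $E$. Thus $(\zeta,\eta+\theta)\in O$ for arbitrarily small $\theta\in E$. This proves the claim.

By transversality, pairs without a common zero form a residual set. Therefore, for a residual set of pairs $(\xi,\eta)$, there is no common zero and the three pairs $(\xi+c\eta,\eta)$, $c=0,1,2$, are good. At any given point at most one of the fields $\xi+c\eta$ vanishes. So for any $p\neq q$ one of them is nonzero at both points, and the Lie algebra generated by $\xi$ and $\eta$ maps onto $J^3_p\oplus J^3_q$. By Theorem \ref{main}, it is dense.

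Now let $X$ be compact, and suppose that $\xi$ and $\eta$ generate a dense subalgebra $\g$. By Proposition \ref{separate} and compactness, finitely many functions in $\B(\g)$ define an embedding of $X$ into a Euclidean space. (First choose an immersion. It is injective on pairs of points near the diagonal, and finitely many further functions separate the remaining pairs.) Likewise, finitely many elements of $\g$ span all tangent spaces. These functions and fields are given by fixed expressions in $\xi$ and $\eta$, and depend continuously on them. Both properties therefore persist for nearby pairs, and the proof of Theorem \ref{main} uses nothing else.
\end{proof}

\begin{corollary}\label{control}
Let $X$ be compact. For an open and dense set of pairs $(\xi,\eta)$, every diffeomorphism of $X$ isotopic to the identity is a $C^\infty$-limit of diffeomorphisms of the form
\[\exp(a_1\xi)\exp(b_1\eta)\cdots\exp(a_l\xi)\exp(b_l\eta),\qquad a_i,b_i\in\R .\]
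\end{corollary}

\begin{proof}
Suppose that $\xi$ and $\eta$ generate a dense subalgebra. Let $G$ be the closure of the group generated by their flows, and let $\mathfrak h$ be the set of vector fields whose flows lie in $G$. This set is closed, and is stable under scalars and under $G$. It is stable under sums by the Trotter formula
\[\exp(\theta+\theta')=\lim_{j\to\infty}\bigl(\exp(\theta/j)\exp(\theta'/j)\bigr)^j .\]
It is stable under brackets, since $[\theta,\theta']$ is the derivative of $(\exp s\theta)^*\theta'$ at $s=0$. Hence $\mathfrak h=\V$.

A diffeomorphism isotopic to the identity is the time one map of a time-dependent field $\theta_s$. So it is the limit of the products $\exp(\theta_{(j-1)/j}/j)\cdots\exp(\theta_0/j)$, which lie in $G$.

Both limit formulas are standard for uniform convergence on compact sets. Applying them to the prolongations of the fields to the bundle of $r$-frames gives convergence in $C^r$ for every $r$.
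\end{proof}

\begin{remark}
Our results do not cover density among divergence-free or Hamiltonian fields. If $\g$ preserves a volume form and $f\in\A(\g)$, then $\xi(f)=\operatorname{div}(f\xi)=0$ for all $\xi\in\g$, so there are no useful multipliers. In this case $\g$ embeds in the module of $(N-1)$-forms, which is one of the exceptional modules of \cite{BNZ}.
\end{remark}

\section{Affine Varieties}

We now pass to the algebraic setting. The example in Section 2 shows that a condition at infinity is needed.

\begin{definition}
We say that $\g$ has enough poles if there are functions $f_1,\ldots,f_r\in\A$ and nonzero fields $\xi_1,\ldots,\xi_r$ such that $\A$ is a finite module over $\K[f_1,\ldots,f_r]$, and $f_i^j\xi_i\in\g$ for all $i$ and all $j\geq0$.
\end{definition}

The set
\[I(\g)=\{f\in\A\mid f\V\subset\g\}\]
is an ideal of $\A$. By (\ref{leibniz}), it is stable under $\g$.

\begin{proposition}\label{conductor}
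Suppose that $\g$ is full at some point, that it has enough poles, and that $\A(\g)$ generates the field of rational functions on $X$. Then $I(\g)\neq0$. If moreover $\g$ spans every tangent space, then $\g=\V$.
\end{proposition}

\begin{proof}
Let $f_i$ and $\xi_i$ be as in the definition. By Proposition \ref{separate}(a), the differentials of the multipliers span the cotangent space at a general point. So for each $i$ there is $u_i\in\A(\g)$ with $c_i=\xi_i(u_i)\neq0$. Since $\A(\g)$ is stable under $\g$, we have
\[c_if_i^j=(f_i^j\xi_i)(u_i)\in\A(\g)\qquad\text{for all }j\geq0 .\]
Put $c=c_1\cdots c_r$ and $\A'=\A(\g)[f_1,\ldots,f_r]$. It follows that $c\A'\subset\A(\g)$.

The $\A'$-module $\A$ has finitely many generators, and each is a quotient of two multipliers. Let $b$ be a common denominator for them. Then $b\A\subset\A'$, and so $bc\A\subset\A(\g)$.

Choose $\eta_1,\ldots,\eta_N\in\g$ that are linearly independent at some point. The module $\V/\sum\A\eta_i$ is a finitely generated torsion module, so it is annihilated by some $a\neq0$. Hence
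\[abc\,\V\subset\sum_i\A(\g)\eta_i\subset\g ,\]
and $abc$ is a nonzero element of $I(\g)$.

Suppose that $\g$ spans $T_pX$, and take a nonzero $f\in I(\g)$ with the least order of vanishing at $p$. If this order were positive, then $\xi(f)\in I(\g)$ would have smaller order for a suitable $\xi\in\g$. So $f(p)\neq0$. If $\g$ spans every tangent space, then $I(\g)$ has no zeros, and $1\in I(\g)$ by the Nullstellensatz.
\end{proof}

\begin{theorem}\label{algebraic}
A Lie subalgebra $\g\subset\V$ is equal to $\V$ if and only if it is full at every point, separates points, and has enough poles.
\end{theorem}

\begin{proof}
It is clear that $\V$ has these properties. Conversely, suppose that $\g$ has them. By Proposition \ref{separate}(b), the multipliers separate the points of $X$. Since $X\times X$ is noetherian, finitely many of them already do so. They define an injective morphism from $X$ to an affine space, which in characteristic $0$ is birational onto its image. Now Proposition \ref{conductor} applies.
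\end{proof}

\section{Density Property and Gizatullin Surfaces}

In this section $X$ is a smooth irreducible affine variety over $\C$ with $N\geq2$. A field in $\V$ is \emph{complete} if its holomorphic flow exists for all complex times. Let $\Lie(X)\subset\V$ be the Lie algebra generated by the complete fields, so that the algebraic density property means $\Lie(X)=\V$. If $\xi$ is complete and $\xi^2(f)=0$, then $f\xi$ is complete \cite{Va}, since $f$ is an affine function of time on each trajectory.

Locally nilpotent derivations of $\A$ are complete, and $X$ is called \emph{flexible} if they span every tangent space \cite{AFKKZ}. We use the following facts about a nonzero locally nilpotent derivation $\delta$ \cite[Chapter 1]{Fr}. Its kernel is algebraically closed in $\A$ and has transcendence degree $N-1$. There is $s\in\A$ with $\delta(s)\neq0$ and $\delta^2(s)=0$. For any such $s$, the algebra $\A$ lies in the polynomial ring $K[s]$, where $K$ is the field of fractions of $\ker\delta$.

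\begin{lemma}\label{lnd}
Suppose that locally nilpotent derivations span the tangent space at some point. Then $\g=\Lie(X)$ is full at some point, and $\A(\g)$ generates the field of rational functions on $X$.
\end{lemma}

\begin{proof}
Choose locally nilpotent derivations $\delta_1,\ldots,\delta_N$ that are linearly independent at some point. For each $i$, choose $s_i$ as above and algebraically independent functions $y_{i1},\ldots,y_{i,N-1}\in\ker\delta_i$. At a general point $p$ the vectors $\delta_i(p)$ are independent, $\delta_i(s_i)(p)\neq0$, and the differentials of $y_{i1},\ldots,y_{i,N-1}$ are independent for each $i$. Subtracting constants, we may assume that all $s_i$ and $y_{ij}$ vanish at $p$. Take coordinates at $p$ with $\delta_i(p)=\partial_i$.

The lowest homogeneous terms of the Taylor series of elements of $\g$ span a graded Lie subalgebra $\gr\g\subset\LL$. For any monomial $\mu$ in $y_{i1},\ldots,y_{i,N-1}$, the fields $\mu\delta_i$ and $\mu s_i\delta_i$ are complete. The linear parts of the $y_{ij}$ span the same space as the $t_l$ with $l\neq i$, and the linear part of $s_i$ involves $t_i$. So $\gr\g$ contains every field $g\partial_i$ in which $g$ has degree at most one in $t_i$.

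Let $l\neq i$, and suppose that $f$ does not involve $t_l$ and $g$ does not involve $t_i$. The identity
\[[f\partial_l,\,t_lg\partial_i]-[t_lf\partial_l,\,g\partial_i]=fg\,\partial_i ,\]
which underlies the criterion of \cite{KK1}, shows that $fg\partial_i\in\gr\g$. Every monomial is such a product $fg$. Hence $\gr\g=\LL$, and $\g$ is full at $p$.

By Proposition \ref{separate}(a), there is $u\in\A(\g)$ with $\delta_1(u)\neq0$. If $\delta_1^2(f)=0$, then $f\delta_1\in\g$, so both $f\delta_1(u)$ and $\delta_1(u)$ are multipliers. Thus the field generated by $\A(\g)$ contains $\ker\delta_1$ and $s_1$, and these generate all rational functions.
\end{proof}

We call $f\in\A$ a \emph{first integral} if $\xi(f)=0$ for some nonzero complete field $\xi\in\V$.

\begin{theorem}\label{adp}
Suppose that locally nilpotent derivations span the tangent space at some point, and that $\A$ is integral over the subalgebra generated by first integrals. Then $I(\Lie(X))\neq0$. Moreover, $X$ has the algebraic density property if and only if $\Lie(X)$ spans every tangent space.
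\end{theorem}

\begin{proof}
Since $\A$ is finitely generated, it is a finite module over the algebra generated by finitely many first integrals $f_1,\ldots,f_r$. If $\xi_i$ is a nonzero complete field that annihilates $f_i$, then all the fields $f_i^j\xi_i$ are complete. So $\Lie(X)$ has enough poles, and the theorem follows from Lemma \ref{lnd} and Proposition \ref{conductor}.
\end{proof}

\begin{corollary}\label{reductive}
A smooth flexible affine variety with a faithful action of a connected reductive group of dimension at least two has the algebraic density property.
\end{corollary}

\begin{proof}
The group contains a two-dimensional torus or a copy of $SL_2$ or $PSL_2$. Every nonzero element of the Lie algebra of this subgroup acts by a nonzero complete field, and $\A$ is a sum of finite-dimensional simple modules over the subgroup. For the torus, each weight vector is annihilated by a nonzero element of the Lie algebra. In the other case, each simple module is spanned by translates of a highest weight vector, and each translate is annihilated by a nonzero nilpotent element. In both cases first integrals span $\A$, and Theorem \ref{adp} applies.
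\end{proof}

We call a smooth affine surface a \emph{Gizatullin surface} if it has two nonzero locally nilpotent derivations with different kernels. These are the surfaces other than $\C\times\C^*$ that can be completed by a chain of smooth rational curves \cite{Gi}, \cite{Du}. For them, the hypothesis of Theorem \ref{adp} on first integrals always holds.

\begin{lemma}\label{finite}
Let $\delta_1,\delta_2$ be nonzero locally nilpotent derivations with different kernels on a smooth affine surface, and let $h_i\in\ker\delta_i$ be nonconstant. Then $\A$ is a finite module over $\C[h_1,h_2]$.
\end{lemma}

\begin{proof}
The kernel of $\delta_i$ is the algebraic closure of $\C[h_i]$ in $\A$. Hence $\delta_1(h_2)\neq0$ and $\delta_2(h_1)\neq0$, and $h_1,h_2$ are algebraically independent. Let $S$ be the integral closure of $\C[h_1,h_2]$ in the field of rational functions on $X$. It is a normal domain, finite over $\C[h_1,h_2]$, and contained in $\A$.

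Suppose that $S\neq\A$. Then there is a prime $\mathfrak p\subset S$ of height one whose valuation $v$ is negative on some $g\in\A$. The ring $S/\mathfrak p$ has dimension one, so one of the $h_i$, say $h_1$, is transcendental over $\C$ modulo $\mathfrak p$. Thus $v$ is trivial on $\C(h_1)$. It is then trivial on the field of fractions $K$ of $\ker\delta_1$, which is algebraic over $\C(h_1)$.

Choose $s$ for $\delta_1$ as above, so that $\A\subset K[s]$. From $v(g)<0$ we get $v(s)<0$. It follows that $v$ is negative on every element of $K[s]$ outside $K$. In particular $v(h_2)<0$, which is impossible because $h_2\in S$.
\end{proof}

\begin{theorem}\label{gizatullin}
Let $X$ be a smooth Gizatullin surface. Then $\Lie(X)$ has finite codimension in $\V$. The surface $X$ has the algebraic density property if and only if its complete algebraic vector fields have no common zero. In particular, it has this property if $\operatorname{Aut}(X)$ acts transitively.
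\end{theorem}

\begin{proof}
Take $\delta_i$ and $h_i$ as in Lemma \ref{finite}. The matrix $\bigl(\delta_i(h_j)\bigr)$ has nonzero determinant, so $\delta_1$ and $\delta_2$ span the tangent space at a general point. By Lemma \ref{finite} and Theorem \ref{adp}, the ideal $I=I(\Lie(X))$ is nonzero.

This ideal is stable under $\delta_i$. Applying a suitable power of $\delta_i$ to one of its nonzero elements, we find a nonzero $k_i\in I\cap\ker\delta_i$. If some $k_i$ is constant, then $I=\A$. Otherwise $\A/(k_1,k_2)$ is finite-dimensional by Lemma \ref{finite}. In either case $\A/I$ is finite-dimensional, and hence so is $\V/I\V$. Since $I\V\subset\Lie(X)$, the first assertion follows.

Let $p$ be a zero of $I$, and let $\xi$ be a complete field. For $f\in I$, all the functions $\xi^j(f)$ vanish at $p$, so $f$ vanishes on the trajectory of $\xi$ through $p$. But $I$ has only finitely many zeros, so $\xi(p)=0$. Thus, if the complete fields have no common zero, then $I=\A$ and $\Lie(X)=\V$. Conversely, if all complete fields vanish at $p$, then so do all elements of $\Lie(X)$, and $\Lie(X)\neq\V$.

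Finally, the common zeros of the complete fields form a proper subset of $X$ that is invariant under $\operatorname{Aut}(X)$. It is empty when the action is transitive.
\end{proof}

\end{document}
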